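\documentclass[reqno]{amsart}

\usepackage[a4paper,margin=1.4in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\FF}{\mathrm{F}}
\newcommand{\one}{\mathbf{1}}

\DeclareMathOperator{\FP}{FP}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Invariant measures and finiteness properties of full groups]{On invariant measures and finiteness properties of topological full groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

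\begin{abstract}
We prove that an invariant probability measure obstructs the higher finiteness properties of topological full groups. If a minimal groupoid of germs on the Cantor set has such a measure and has homological dimension $d$ over a field, then no group between its alternating group and its full group is of type $\FP_{d+1}$. For Hausdorff groupoids the same holds with asymptotic dimension in place of homological dimension. Thus, in finite dimension, a full group of type $\FF_\infty$ is never amenable. The case $d=1$ contains a theorem of Matui, and the case $d=2$ shows that the recently constructed finitely presented simple amenable group is not of type $\FP_3$.
\end{abstract}

\maketitle

\noindent Topological full groups are one of the main sources of infinite simple groups, and their finiteness properties depend strongly on the underlying dynamics. Thompson's group $V$ is of type $\FF_\infty$ \cite{Brown1987}, and so are the full groups of irreducible one-sided shifts of finite type \cite{Matui2015} and of their products \cite{Li2021}. None of these groups preserves a probability measure on the Cantor set. The measure-preserving case, which includes every amenable example, is less well understood. Matui \cite{Matui2006} proved that the derived subgroup of the full group of an infinite minimal subshift over $\Z$ is simple and finitely generated, but not finitely presented; these groups are amenable by Juschenko \& Monod \cite{JM2013}. Grigorchuk \& Medynets \cite{GM2014} traced the failure of finite presentability to local embeddability into finite groups, and Benli \& \"Ozdemir \cite{BO2026} showed that every finitely presented cover of such a group has a non-abelian free subgroup. However, an invariant measure does not in general prevent finite presentability. A recent preprint of OpenAI \cite{OpenAI2026} obtains an infinite finitely presented simple amenable group from a minimal action of $\Z^2$.

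This leaves open whether a topological full group which preserves a probability measure can be of type $\FF_\infty$, as would be needed to obtain a simple amenable group of type $\FF_\infty$ in the same way. The obstructions above concern presentations, and say nothing in higher degrees. We answer the question negatively for all minimal groupoids of finite dimension: in dimension $d$, an invariant measure excludes type $\FP_{d+1}$ (Corollary~\ref{Cor:full}). The groupoid need not be amenable, have comparison, or come from a free action. The result covers, for example, the free minimal measure-preserving actions of all groups of finite rational homological dimension or finite asymptotic dimension (Corollary~\ref{Cor:actions}), and all minimal Hausdorff groupoids of polynomial growth (Corollary~\ref{Cor:growth}). It also determines the finiteness length of the group in \cite{OpenAI2026} (Corollary~\ref{Cor:polygon}). We make no claim about groupoids of infinite dimension.

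All of this follows from a criterion (Theorem~\ref{Thm:main}) for groups with large rigid stabilizers, which applies to branch groups as well. Its proof has two steps. An invariant measure forces every translate of a clopen set to meet many cells of a fine partition, and the commuting subgroups supported on these cells kill the homology of an associated module in every degree. For a group of type $\FP_{d+1}$, this vanishing passes in degrees at most $d$ to the permutation modules on germs (Theorem~\ref{Thm:vanishing}). We then compare a free resolution for the group with the $d$-dimensional geometry of its germs, and find that such vanishing is impossible.

\section{Background and conventions}

\noindent Throughout, $k$ is a field, $X$ is the Cantor set, groups act on the left, and measures are Borel. Our reference for group homology is Brown \cite{Brown1982}, and for groupoids of germs and their full groups it is Nekrashevych \cite{Nek2019}.

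\subsection{Homological conventions}\label{Subsec:hom}
A group $G$ is of type $\FP_n(k)$ if the trivial $kG$-module $k$ has a free resolution $P_\bullet$ in which $P_0,\dots,P_n$ are finitely generated. We always take $P_0=kG$. Type $\FF_n$ implies type $\FP_n$, which implies type $\FP_n(k)$ for every $k$. For $n\geq 1$, each of these properties implies finite generation.

For a $G$-set $\Omega$, we write $k^\Omega$ for the module of all functions $\Omega\to k$, and $k[\Omega]$ for the submodule of finitely supported ones. We shall use the following consequence of the Lyndon--Hochschild--Serre spectral sequence: if $K$ is normal in $H$ and $M$ is a $kH$-module, then
\begin{equation}\label{Eq:normal}
H_q(K;M)=0 \text{ for all } q<N \quad\Longrightarrow\quad H_q(H;M)=0 \text{ for all } q<N.
\end{equation}

\subsection{Germs and their dimension}\label{Subsec:germs}
Let $G\leq\Homeo(X)$. For a clopen set $V$, the \textit{rigid stabilizer} $G[V]$ consists of the elements fixing $X\setminus V$ pointwise. For $x\in X$, put
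\[
G_x^0=\bigcup_{U\ni x} G[X\setminus U] \qquad\text{and}\qquad Y_x=G/G_x^0,
\]
where $U$ runs over the clopen neighbourhoods of $x$. Thus $Y_x$ is the set of germs $[g,x]$ of elements $g\in G$ at $x$. The \textit{groupoid of germs} $\cG$ is the union of the $Y_x$, with the topology generated by the sets $[g,U]=\{[g,x] : x\in U\}$ for $U$ clopen. It is Hausdorff if and only if, for each $g\in G$, the open set $\{x : g\in G_x^0\}$ is also closed.

Let $R=C(X,k)$ be the ring of locally constant functions. The \textit{Steinberg algebra} $A=k\cG$ \cite{Steinberg2010} is the span of the functions $\one_{[g,U]}\colon\cG\to k$, under convolution. It contains $R$ via $\one_U=\one_{[1,U]}$, and $g\mapsto\one_{[g,X]}$ defines a ring homomorphism $kG\to A$. Moreover, $R$ is a left $A$-module, with $\one_{[g,U]}\cdot f=(\one_Uf)\circ g^{-1}$. The \textit{homological dimension} $\hd_k\cG$ is the flat dimension of this module, i.e.\ the supremum of those $n$ for which the groupoid homology $\Tor_n^A(M,R)$ is non-zero for some right $A$-module $M$.

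If $G$ has a finite symmetric generating set $S$, then joining $y$ to $sy$ for each $s\in S$ makes $Y_x$ a connected locally finite graph, the \textit{graph of germs} at $x$. We have $\asdim Y_x\leq d$ if, for every $\rho$, there is a partition of $Y_x$ into sets of uniformly bounded diameter such that each closed ball of radius $\rho$ meets at most $d+1$ of them; see \cite{BD2008}. If two finitely generated groups have the same groupoid of germs, then by compactness each generator of one is given piecewise by finitely many elements of the other. Their graphs of germs at $x$ are therefore bi-Lipschitz equivalent.

\subsection{Full groups and local aperiodicity}\label{Subsec:full}
Let $\Gamma\leq\Homeo(X)$ act minimally, and let $\cG$ be its groupoid of germs; we then call $\cG$ \textit{minimal}. The \textit{topological full group} $\sF(\cG)$ consists of the homeomorphisms of $X$ all of whose germs lie in $\cG$. Each of these is given piecewise by finitely many elements of $\Gamma$, and so preserves every $\Gamma$-invariant measure. A \textit{$3$-cycle} is an element $t\in\sF(\cG)$ of order $3$ supported on a disjoint union $W\sqcup tW\sqcup t^2W$, with $W$ clopen. The $3$-cycles generate the \textit{alternating group} $\sA(\cG)$, which is simple \cite[Theorem~4.1]{Nek2019}. We call $G$ an \textit{intermediate group} of $\cG$ if
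\[
\sA(\cG)\leq G\leq\sF(\cG).
\]
Each $3$-cycle lies in a copy of $\Sym(3)$ inside $\sF(\cG)$, so the derived subgroup of $\sF(\cG)$ is intermediate.

Only one property of these groups will matter. We say that $G\leq\Homeo(X)$ is \textit{locally aperiodic} if, for every non-empty clopen set $V$, the group $G[V]$ has a finitely generated subgroup with no finite orbit in $V$.

\begin{lemma}\label{Lem:aperiodic}
Let $G$ be an intermediate group of a minimal groupoid of germs $\cG$. Then the groupoid of germs of $G$ is $\cG$. If $G$ is finitely generated, then it is locally aperiodic.
\end{lemma}
\begin{proof}
Let $V$ be a non-empty clopen set. Every $\Gamma$-orbit is dense, and so meets $V$ in an infinite set. We claim that if $g\in\Gamma$ and $x,gx\in V$, then $[g,x]$ is the germ of an element of $G[V]$. Suppose first that $gx\neq x$. Choose $h\in\Gamma$ with $hx\in V\setminus\{x,gx\}$, and a clopen neighbourhood $W$ of $x$ such that $W,gW,hW$ are disjoint subsets of $V$. The $3$-cycle given by $g$ on $W$, by $hg^{-1}$ on $gW$ and by $h^{-1}$ on $hW$ is as required. If $gx=x$, then $[g,x]$ is the product of a germ from $x$ to another point of $V$ and a germ back to $x$, and the first case applies to both factors. This proves the claim. Taking $V=X$ gives the first assertion.

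Now let $G$ be finitely generated. By minimality and compactness, there is an $r$ such that every point of $X$ is moved into $V$ by an element of $G$ of word length at most $r$. Hence any two points of $V$ in the same $G$-orbit are joined by a sequence of points of $V$, each obtained from the previous one by an element $g$ of length at most $2r+1$. For each such $g$, the claim and the compactness of $V\cap g^{-1}V$ provide finitely many elements of $G[V]$ such that, at each point of $V\cap g^{-1}V$, one of them agrees with $g$. Together, these elements generate a subgroup of $G[V]$ whose orbits in $V$ are the infinite sets $Gx\cap V$.
\end{proof}

Finitely generated branch groups, acting on the boundary of the tree, are also locally aperiodic. Indeed, the rigid stabilizer of a cylinder is a direct factor of a subgroup of finite index, and has the same orbits in the cylinder as that subgroup.

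\section{A vanishing theorem}

\subsection{Commuting subgroups kill homology}
Let $H$ be a group and $\Omega$ an $H$-set. Suppose we are given vector spaces $M_\omega$ for $\omega\in\Omega$, and isomorphisms $h\colon M_\omega\to M_{h\omega}$ for $h\in H$ which compose according to the group law. Then $M=\prod_{\omega}M_\omega$ is a $kH$-module, with $(hm)_{h\omega}=hm_\omega$. We say that such a module is \textit{fibred over} $\Omega$. The basic example is $k^\Omega$. Our first lemma is the usual device of pushing a $0$-chain to infinity, familiar from coarse homology (cf.\ \cite{BW1992}).

\begin{lemma}\label{Lem:push}
If $H$ is finitely generated and has no finite orbit in $\Omega$, and $M$ is fibred over $\Omega$, then $H_0(H;M)=0$.
\end{lemma}
\begin{proof}
Let $S$ be a finite symmetric generating set, and choose a rooted spanning tree in the Schreier graph of each orbit. Call a vertex \textit{heavy} if it has infinitely many descendants. The roots are heavy, and every heavy vertex has a heavy child. Let $p(\omega)$ be a heavy child of $\omega$ if $\omega$ is heavy, and the parent of $\omega$ otherwise. A trajectory of $p$ moves towards the root until it reaches a heavy vertex, and from then on moves away from the root. Thus no trajectory repeats a vertex. A trajectory through $\omega$ starts either on the path from the root to $\omega$, or in one of the finitely many finite subtrees hanging from that path. Hence for each $\omega$ there are only finitely many pairs $(j,\omega')$ with $p^j(\omega')=\omega$.

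Choose $s_\omega\in S$ with $p(\omega)=s_\omega\omega$. For $s\in S$, let $e_s\colon M\to M$ be the projection onto the coordinates $\omega$ with $s_\omega=s$, and put $T=\sum_{s\in S}se_s$. For $m\in M$ we have
\[
(Tm)_\omega=\sum_{p(\omega')=\omega}s_{\omega'}m_{\omega'}.
\]
The sum $f=\sum_{j\geq0}T^jm$ is therefore finite in each coordinate, and
\[
m=f-Tf=\sum_{s\in S}(1-s)e_sf.
\]
So $m$ vanishes in the coinvariants $H_0(H;M)$.
\end{proof}

Each further commuting factor gives one more degree of vanishing. It is important here that no finiteness property is required of the factors themselves.

\begin{lemma}\label{Lem:product}
Let $H=K_1\times\dots\times K_N$ act on $\Omega$. Suppose that each $K_i$ has a finitely generated subgroup with no finite orbit in the orbit set $(K_1\times\dots\times K_{i-1})\backslash\Omega$. If $M$ is fibred over $\Omega$, then $H_q(H;M)=0$ for all $q<N$.
\end{lemma}
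\begin{proof}
The space $H_0(K_1;M)$ is a quotient of the coinvariants under any subgroup of $K_1$, so it is zero by Lemma~\ref{Lem:push}. This settles the case $N=1$. Let $N>1$, put $H'=K_2\times\dots\times K_N$ and $\Omega'=K_1\backslash\Omega$, and note that the action of $H'$ on $\Omega'$ again satisfies the hypothesis.

The bar complex computing $H_\ast(K_1;M)$ is a direct sum of copies of $M$, indexed by tuples of elements of $K_1$. It is the directed union of the subcomplexes $C(\Sigma;M)$ indexed by finite sets $\Sigma$ of tuples which are closed under taking faces. For $o\in\Omega'$, let $M_o$ be the $kK_1$-module $\prod_{\omega\in o}M_\omega$. Since $\Sigma$ is finite, $C(\Sigma;M)=\prod_o C(\Sigma;M_o)$. Products and direct limits of vector spaces are exact, so
\[
H_q(K_1;M)=\varinjlim_\Sigma\ \prod_{o\in\Omega'}H_q\bigl(C(\Sigma;M_o)\bigr).
\]
As $H'$ commutes with $K_1$, it acts on these complexes through the coefficients alone. Each term of the direct limit is thus a $kH'$-module fibred over $\Omega'$. Homology commutes with direct limits, so by induction $H_p(H';H_q(K_1;M))=0$ whenever $p<N-1$. This group also vanishes when $q=0$. The Lyndon--Hochschild--Serre spectral sequence therefore has no non-zero term of total degree less than $N$.
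\end{proof}

\subsection{Translates of a clopen set}
We now come to the key lemma, which is the only place where the invariance of the measure is used. When $U=X$, it is a homological analogue of the vanishing of $H^\ast(F;\Z F)$ for Thompson's group $F$, due to Brown \& Geoghegan \cite{BG1984}. We shall need it for arbitrarily small $U$.

\begin{lemma}\label{Lem:key}
Let $G\leq\Homeo(X)$ be locally aperiodic and preserve a probability measure $\mu$. Let $U$ be a clopen set with $\mu(U)>0$, and let $\Omega=G/G[X\setminus U]$. Then $H_q(G;k^\Omega)=0$ for all $q\geq0$.
\end{lemma}
\begin{proof}
We identify $\Omega$ with the set of restrictions $g|_U\colon U\to X$ for $g\in G$, on which $G$ acts by composition. Fix $N\geq1$. Let $\Pi$ be the set of partitions of $X$ into finitely many non-empty clopen cells, each of measure at most $\mu(U)/N$. All $G$-orbits in $X$ are infinite, so $\mu$ has no atoms, and by compactness $\Pi$ is non-empty. The set $\Pi$ is $G$-invariant and closed under common refinement.

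Let $\pi\in\Pi$. The rigid stabilizers of the cells of $\pi$ generate their direct product $G[\pi]=\prod_{V\in\pi}G[V]$. We claim that
\begin{equation}\label{Eq:partition}
H_q(G[\pi];k^\Omega)=0\qquad\text{for all } q<N.
\end{equation}
For $I\subseteq\pi$, let $\Omega_I$ consist of those $\omega\in\Omega$ for which $I$ is exactly the set of cells meeting $\omega(U)$. Each $\Omega_I$ is $G[\pi]$-invariant, and $k^\Omega$ is the finite direct sum of the $k^{\Omega_I}$. Suppose that $\Omega_I$ is non-empty. Since $\mu(\omega(U))=\mu(U)$ for every $\omega$, the set $I$ contains $N$ distinct cells $V_1,\dots,V_N$. Put $K_i=G[V_i]$, and choose a finitely generated subgroup $L_i\leq K_i$ with no finite orbit in $V_i$.

Given $\omega\in\Omega_I$ and $i$, pick $u\in U$ with $\omega(u)\in V_i$. The group $K_1\times\dots\times K_{i-1}$ fixes $V_i$ pointwise. So if $g,h\in L_i$, and $g\omega$ and $h\omega$ lie in the same orbit of this group, then $g\omega(u)=h\omega(u)$. Since $L_i\omega(u)$ is infinite, $L_i$ has no finite orbit in $(K_1\times\dots\times K_{i-1})\backslash\Omega_I$. Lemma~\ref{Lem:product} now gives $H_q(K_1\times\dots\times K_N;k^{\Omega_I})=0$ for $q<N$. This subgroup is normal in $G[\pi]$, so \eqref{Eq:partition} follows from \eqref{Eq:normal} by summing over $I$.

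Next, the permutation modules $k[\Pi^{p+1}]$ for $p\geq0$, with the usual simplicial boundary maps, form an exact resolution of the trivial $kG$-module $k$. This gives a spectral sequence \cite[Chapter~VII]{Brown1982}
\[
E^1_{p,q}=\bigoplus_{\sigma\in G\backslash\Pi^{p+1}}H_q(G_\sigma;k^\Omega)\ \Longrightarrow\ H_{p+q}(G;k^\Omega),
\]
where $G_\sigma$ is the stabilizer of $\sigma=(\pi_0,\dots,\pi_p)$. Let $\pi$ be the common refinement of $\pi_0,\dots,\pi_p$. Then $G_\sigma$ contains $G[\pi]$, and normalizes it because it permutes the cells of $\pi$. By \eqref{Eq:partition} and \eqref{Eq:normal}, we have $E^1_{p,q}=0$ for $q<N$. Hence $H_q(G;k^\Omega)=0$ for $q<N$, and $N$ was arbitrary.
\end{proof}

\subsection{Passing to germs}
A finiteness property allows us to shrink $U$ to a point. This uses the easy direction of Brown's criterion on direct limits \cite{Brown1975}.

\begin{theorem}\label{Thm:vanishing}
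Let $G\leq\Homeo(X)$ be locally aperiodic and preserve a probability measure of full support. If $G$ is of type $\FP_{d+1}(k)$, then
\begin{equation}\label{Eq:vanishing}
H^j(G;k[Y_x])=0\qquad\text{for all } x\in X \text{ and all } j\leq d.
\end{equation}
\end{theorem}
\begin{proof}
Let $P_\bullet$ be a free resolution with $P_0,\dots,P_{d+1}$ finitely generated. For a clopen neighbourhood $U$ of $x$, put $\Omega_U=G/G[X\setminus U]$. The dual space of $k[\Omega_U]$ is $k^{\Omega_U}$. For $j\leq d+1$, the natural map
\[
k^{\Omega_U}\otimes_{kG}P_j\longrightarrow\Hom_{kG}(P_j,k[\Omega_U])^\ast,\qquad \varphi\otimes v\longmapsto\bigl(f\mapsto\varphi(f(v))\bigr),
\]
is an isomorphism. So for $j\leq d$ the dual space of $H^j(G;k[\Omega_U])$ is $H_j(G;k^{\Omega_U})$, which is zero by Lemma~\ref{Lem:key}. Finally, $k[Y_x]=\varinjlim_Uk[\Omega_U]$, and $\Hom_{kG}(P_j,-)$ commutes with direct limits for $j\leq d+1$. Hence $H^j(G;k[Y_x])=\varinjlim_UH^j(G;k[\Omega_U])=0$ for $j\leq d$.
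\end{proof}

In degree one, this has a geometric meaning which needs no assumption on dimension.

\begin{corollary}\label{Cor:ends}
Let $G\leq\Homeo(X)$ be locally aperiodic and preserve a probability measure of full support. If $G$ is of type $\FP_2(k)$, then all of its graphs of germs are one-ended.
\end{corollary}
\begin{proof}
The graph $Y_x$ is infinite. If $B\subseteq Y_x$ has finite edge boundary, then $g\mapsto g\one_B-\one_B$ is a $1$-cocycle with values in $k[Y_x]$. By Theorem~\ref{Thm:vanishing} it is a coboundary, so $\one_B$ differs from a constant function at only finitely many points.
\end{proof}

\section{An obstruction to $\FP_{d+1}$}

\subsection{Vanishing forces large dimension}
We now show that \eqref{Eq:vanishing} cannot hold in dimension at most $d$, for either notion of dimension from \S\ref{Subsec:germs}. In both cases the obstruction is the constant function $1$.

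\begin{lemma}\label{Lem:hd}
Let $G\leq\Homeo(X)$ be of type $\FP_{d+1}(k)$ and satisfy \eqref{Eq:vanishing}. Then its groupoid of germs $\cG$ has $\hd_k\cG\geq d+1$.
\end{lemma}
\begin{proof}
For a right $R$-module $Q$ and $x\in X$, let $Q_x$ be the quotient of $Q$ by the elements annihilated by $\one_U$ for some clopen $U\ni x$. This is the localization at the set of these idempotents, so $Q\mapsto Q_x$ is exact. By compactness, if $Q_x=0$ for every $x$, then $Q=0$.

We claim that $A_x\cong k[Y_x]$ as left $kG$-modules. Restricting functions from $\cG$ to $Y_x$ gives an equivariant surjection $A\to k[Y_x]$, which factors through $A_x$. Suppose that $a=\sum_i\lambda_i\one_{[g_i,U_i]}$ restricts to zero. Choose a clopen $U\ni x$ so small that it is contained in or disjoint from each $U_i$, and that any two $g_i$ with the same germ at $x$ agree on $U$. Collecting terms according to their germs at $x$ gives $a\one_U=0$, which proves the claim.

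Let $P_\bullet$ be a free resolution with $P_0,\dots,P_{d+1}$ finitely generated, and consider the complex of right $A$-modules $D^j=\Hom_{kG}(P_j,A)$. For $j\leq d+1$ the module $D^j$ is free of finite rank, and there are natural isomorphisms
\[
(D^j)_x\cong\Hom_{kG}(P_j,k[Y_x]),\qquad D^j\otimes_AR\cong\Hom_{kG}(P_j,R).
\]
By the first of these and \eqref{Eq:vanishing}, we have $H^j(D^\bullet)_x=0$ for all $x$ and all $j\leq d$. So $D^\bullet$ is exact in these degrees. If $C$ denotes the cokernel of $D^d\to D^{d+1}$, then
\[
0\to D^0\to D^1\to\dots\to D^{d+1}\to C\to0
\]
is a free resolution of $C$. By the second isomorphism,
\[
\Tor^A_{d+1}(C,R)=\ker(D^0\otimes_AR\to D^1\otimes_AR)=H^0(G;R).
\]
The right-hand side contains the constant functions, and so is non-zero.
\end{proof}

The geometric version is a \v{C}ech-type argument, of the kind used in Roe's coarse cohomology \cite{Roe1993}.

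\begin{lemma}\label{Lem:asdim}
Let $G\leq\Homeo(X)$ be of type $\FP_{d+1}(k)$ and satisfy \eqref{Eq:vanishing}. If its groupoid of germs is Hausdorff, then $\asdim Y_x\geq d+1$ for every $x\in X$.
\end{lemma}
\begin{proof}
Fix a finite symmetric generating set, and a free resolution with $P_j=(kG)^{m_j}$ for $j\leq d+1$. A \textit{$j$-cochain} on a $G$-set $Y$ will mean an element of $\Hom_{kG}(P_j,k^Y)$, that is, a function $Y\to k^{m_j}$. The finitely supported ones form $\Hom_{kG}(P_j,k[Y])$, and the only $(-1)$-cochain is zero. There are a constant $c$ and matrices $\Lambda_{j,g}$ over $k$, independent of $Y$, such that in degrees $j\leq d$ the coboundary is given by
\begin{equation}\label{Eq:local}
(\delta f)(y)=\sum_{|g|\leq c}\Lambda_{j,g}f(g^{-1}y).
\end{equation}
In particular, $\delta f$ is supported within distance $c$ of the support of $f$.

We first make \eqref{Eq:vanishing} uniform. Fix $r$. For $s\geq r$, let $Z_s$ be the set of $z\in X$ such that, in each degree $j\leq d$, every cocycle on $Y_z$ supported in the $r$-ball about $[1,z]$ is the coboundary of a cochain supported in the $s$-ball. The cocycles in question form finite-dimensional spaces, so by \eqref{Eq:vanishing} the increasing sets $Z_s$ cover $X$. By \eqref{Eq:local}, whether $z\in Z_s$ depends only on which elements of length at most $2(s+c)$ lie in $G_z^0$. As the groupoid is Hausdorff, $Z_s$ is open, and so $Z_s=X$ for some $s$. Now fix $x$ and put $Y=Y_x$. For every $g\in G$, the map $[h,gx]\mapsto[hg,x]$ is an isomorphism of $G$-sets $Y_{gx}\to Y$, sending $[1,gx]$ to $[g,x]$. We have therefore proved:
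\begin{itemize}
\item[$(\ast)$] For every $r$ there is an $s$ such that any cocycle on $Y$ of degree at most $d$ which is supported in an $r$-ball is the coboundary of a cochain supported in the concentric $s$-ball.
\end{itemize}

Suppose that $\asdim Y\leq d$. Choose a partition $(B_a)_{a\in I}$ of $Y$ into uniformly bounded sets such that each ball of radius $(d+1)c$ meets at most $d+1$ of them, and order $I$ linearly. For $p,t\geq0$, let $E_p^j(t)$ be the space of all families $(f_\sigma)$, indexed by the $(p+1)$-element subsets $\sigma\subseteq I$, in which $f_\sigma$ is a $j$-cochain supported on the set of points lying within distance $t$ of $B_a$ for every $a\in\sigma$. Let $E_{-1}^j(t)$ be the space of all $j$-cochains. Equivalently,
\[
E_p^j(t)=\prod_{y\in Y}\widetilde C_p\bigl(\Delta_t(y);k^{m_j}\bigr),
\]
where $\widetilde C_\bullet$ denotes augmented simplicial chains, and $\Delta_t(y)$ is the simplex on the finite non-empty set of those $a$ for which $B_a$ meets the $t$-ball about $y$. The simplicial boundary $\partial$ thus makes $E^j_\bullet(t)$ an exact complex. Applying $\delta$ to each $f_\sigma$ gives maps $\delta\colon E_p^j(t)\to E_p^{j+1}(t+c)$ which commute with $\partial$.

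Put $E_p^j=\bigcup_tE_p^j(t)$. For $p\geq0$, the complex $(E_p^\bullet,\delta)$ is exact in degrees $j\leq d$. Indeed, the components of a cocycle in $E_p^j(t)$ have supports of uniformly bounded diameter. Applying $(\ast)$ to each non-zero component, with a ball centred in its support, gives a primitive in $E_p^{j-1}(t+s)$ for some $s$.

The constant function $\one_Y$ is a $0$-cocycle. Let $f_0=(\one_{B_a})_{a\in I}\in E_0^0(0)$, so that $\partial f_0=\one_Y$. We choose inductively
\[
f_p\in E_p^p(pc)\quad\text{with}\quad\partial f_p=\delta f_{p-1}\qquad(1\leq p\leq d+1).
\]
This is possible by exactness of $\partial$, because $\partial\delta f_{p-1}=\delta\partial f_{p-1}=0$. By the choice of partition, $E_{d+1}^{d+1}((d+1)c)=0$. Hence $f_{d+1}=0$, and so $\delta f_d=0$.

We now descend. Put $b_{d+1}=0$. Suppose that $1\leq p\leq d$, and that $b_{p+1}\in E_{p+1}^p$ has been chosen with $\delta(f_p-\partial b_{p+1})=0$. By exactness of $\delta$, there is $b_p\in E_p^{p-1}$ with $\delta b_p=f_p-\partial b_{p+1}$. Then
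\[
\delta(f_{p-1}-\partial b_p)=\partial f_p-\partial(f_p-\partial b_{p+1})=0,
\]
and we may continue. In the end $f_0-\partial b_1$ is a cocycle in $E_0^0$, and so is zero. This gives $\one_Y=\partial f_0=\partial\partial b_1=0$, a contradiction.
\end{proof}

\subsection{The criterion and its consequences}
Putting the two steps together gives our main result.

\begin{theorem}\label{Thm:main}
Let $G\leq\Homeo(X)$ be locally aperiodic and preserve a probability measure of full support. Let $\cG$ be its groupoid of germs, and let $d\geq0$. Suppose that either
\begin{enumerate}
\item $\hd_k\cG\leq d$; or
\item $G$ is finitely generated, $\cG$ is Hausdorff, and $\asdim Y_x\leq d$ for some $x\in X$.
\end{enumerate}
Then $G$ is not of type $\FP_{d+1}(k)$. In particular, it is not of type $\FP_{d+1}$ or $\FF_{d+1}$.
\end{theorem}
\begin{proof}
If $G$ were of type $\FP_{d+1}(k)$, it would satisfy \eqref{Eq:vanishing} by Theorem~\ref{Thm:vanishing}. Then Lemma~\ref{Lem:hd} would contradict (1), and Lemma~\ref{Lem:asdim} would contradict (2).
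\end{proof}

For full groups of minimal actions, the only hypotheses that remain are the measure and the dimension.

\begin{corollary}\label{Cor:full}
Let $\Gamma\leq\Homeo(X)$ act minimally and preserve a probability measure, and let $\cG$ be its groupoid of germs. Suppose either that $\hd_k\cG\leq d$, or that $\cG$ is Hausdorff and $\Gamma$ is finitely generated with a graph of germs of asymptotic dimension at most $d$. Then no group $G$ with $\sA(\cG)\leq G\leq\sF(\cG)$ is of type $\FP_{d+1}(k)$.
\end{corollary}
\begin{proof}
We may assume that $G$ is finitely generated. By Lemma~\ref{Lem:aperiodic}, it is then locally aperiodic with groupoid of germs $\cG$. It preserves the measure, which has full support by minimality. In the second case, the graphs of germs of $G$ are bi-Lipschitz equivalent to those of $\Gamma$. So Theorem~\ref{Thm:main} applies.
\end{proof}

Every action of an amenable group on $X$ has an invariant probability measure. We therefore obtain the answer announced in the introduction.

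\begin{corollary}\label{Cor:amenable}
Let $\cG$ be a minimal groupoid of germs on $X$ which has finite homological dimension over some field. If an intermediate group $G$ of $\cG$ is of type $\FP_\infty$, then $G$ preserves no probability measure on $X$, and in particular is not amenable.
\end{corollary}

We next specialize to actions which are \textit{topologically free}, meaning that no non-trivial element fixes a non-empty open set pointwise. Here both dimensions are controlled by the acting group.

\begin{corollary}\label{Cor:actions}
Let $\Gamma$ act on $X$ minimally and topologically freely, preserving a probability measure. Suppose either that $\Gamma$ has homological dimension at most $d$ over $k$, or that $\Gamma$ is finitely generated with $\asdim\Gamma\leq d$. Then no intermediate group is of type $\FP_{d+1}(k)$. In particular, this holds for the topological full group of the action and for its derived subgroup.
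\end{corollary}
\begin{proof}
The groupoid of germs is the transformation groupoid $\Gamma\times X$, which is Hausdorff. If $\Gamma$ is finitely generated, then its graphs of germs are Cayley graphs. Also, $A$ is the crossed product $R\rtimes\Gamma$. It is free as a right $k\Gamma$-module, and $A\otimes_{k\Gamma}k\cong R$. Hence $\Tor_n^A(M,R)\cong H_n(\Gamma;M)$ for every right $A$-module $M$, and so $\hd_k\cG\leq\hd_k\Gamma$. Now apply Corollary~\ref{Cor:full}.
\end{proof}

This covers, among others, all polycyclic groups and all fundamental groups of finite aspherical complexes. For $\Gamma=\Z$ it recovers Matui's theorem on infinite presentation \cite[Theorem~5.7]{Matui2006}, in the form that the groups are not of type $\FP_2$ over any field.

Under polynomial growth, the hypotheses on the measure and on the dimension are both automatic. We use a theorem of Papasoglu \cite{Papasoglu2023}: if $d$ is an integer, and every ball of radius $r\geq1$ in a connected graph has at most $Cr^d$ vertices, then the graph has asymptotic dimension at most $d$.

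\begin{corollary}\label{Cor:growth}
Let $G$ be a finitely generated intermediate group of a minimal Hausdorff groupoid of germs. Suppose that there are a constant $C$ and an integer $d$ such that, in some graph of germs $Y_x$, every ball of radius $r\geq1$ has at most $Cr^d$ vertices. Then $G$ is not of type $\FP_{d+1}$ over any field.
\end{corollary}
\begin{proof}
A subsequence of the balls about $[1,x]$ is a F\o lner sequence in $Y_x$. Push the uniform probability measures on these balls to $X$ by the map $[g,x]\mapsto gx$. Any weak-$\ast$ accumulation point is $G$-invariant. Since $\asdim Y_x\leq d$, Corollary~\ref{Cor:full} applies with $\Gamma=G$.
\end{proof}

Finally, we return to the group of \cite{OpenAI2026}. In \S2 of that paper, a Cantor set $X_0$ is obtained by cutting a $2$-torus along four families of lines, and $\Z^2$ acts on $X_0$ freely and minimally by translations. The group $F_m$ consists of all piecewise translations of $m$ disjoint copies of $X_0$. It is proved there that $A_m=[F_m,F_m]$ is infinite, simple and amenable, and that it is finitely presented for a suitable large $m$.

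\begin{corollary}\label{Cor:polygon}
For every $m\geq1$, neither $A_m$ nor $F_m$ is of type $\FP_3$ over any field. Hence the finitely presented simple amenable group of \cite{OpenAI2026} is of type $\FF_n$ if and only if $n\leq2$.
\end{corollary}
\begin{proof}
The group $F_m$ is the topological full group of the free minimal action of $\Gamma=\Z^2\times\Z/m\Z$ on $X_0\times\Z/m\Z$. Since $\Gamma$ is amenable and has asymptotic dimension $2$, Corollary~\ref{Cor:actions} applies.
\end{proof}

In particular, $\FP_{d+1}$ cannot be replaced by $\FP_d$ in Corollary~\ref{Cor:full}. This is shown for $d=2$ by the group just discussed, and for $d=1$ by Matui's finitely generated groups \cite[Theorem~5.4]{Matui2006}. Nor can the measure be omitted: Thompson's group $V$ is the full group of the one-sided full shift on two letters, whose groupoid has homological dimension one (see e.g.\ \cite{Steinberg2026}). Finally, some condition on rigid stabilizers is needed in Theorem~\ref{Thm:main}, as a free minimal action of $G=\Z^d$ itself shows.

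\end{document}
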